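\documentclass[11pt,reqno]{amsart}
\usepackage{microtype}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\newcommand{\F}{\mathbb{F}}
\newcommand{\nor}{\trianglelefteq}

\begin{document}
\title{Large abelian sections of finite $p$-groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A \emph{section} of a group is a quotient of a subgroup.
We prove that every finite $p$-group $G$ has an abelian section of order at least $|G|^c$, where $c>0$ is an absolute constant.
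This answers a question of Pyber from 1997 (Problem~14.76 in the Kourovka Notebook).
We deduce that every finite solvable group $G$ has a characteristic subgroup of nilpotency class at most $2$ and order at least $|G|^{c'}$, for another absolute constant $c'>0$.
We also deduce that a finite $p$-group of rank $r$ has a powerful characteristic subgroup of index $p^{O(r)}$, which removes the logarithm from a theorem of Lubotzky and Mann.
\end{abstract}

\maketitle

\section{Introduction}

If $G$ is a finite group, a \emph{section} of $G$ is a group $H/K$ with $K\nor H\leqslant G$.
The largest order of an abelian section is thus the maximum of $|H:H'|$ over all $H\leqslant G$.
This can be far larger than the order of any abelian subgroup: Ol'shanskii~\cite{Ols78} found groups of order $p^n$ and class two whose abelian subgroups all have order $p^{O(\sqrt n)}$.
In contrast, a group of order $p^n$ has derived length at most $1+\log_2 n$, so its derived series already supplies an abelian section of order at least $p^{n/(1+\log_2 n)}$.

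Pyber~\cite{Pyb97} asked whether the logarithm can be removed, i.e., whether every finite $p$-group $G$ has an abelian section of order at least $|G|^c$ for some fixed $c>0$.
The question is Problem~14.76 in the Kourovka Notebook~\cite{Kou}, and it has been repeated in \cite{Man99,Sab22,LS24,ES25,Sab26}.
As far as we know, the order of magnitude $n/\log n$ has never been improved.
We answer the question in the affirmative.

\begin{theorem}\label{thMain}
Every finite $p$-group $G$ has an abelian section of order at least $|G|^c$, where $c=10^{-12}$.
\end{theorem}

We have not tried to optimize $c$, but it cannot exceed $1/2$.
Recall that $G$ is \emph{ab-maximal} if $|H:H'|<|G:G'|$ for all $H<G$.
Eberhard and Sabatini~\cite{ES25} constructed, for all $p$ and all large $n$, ab-maximal groups of order $p^{2n-3}$ with $|G:G'|=p^n$.

Sabatini~\cite{Sab22} proved that every finite group $G$ of order at least $3$ has an ab-maximal subgroup, and hence a subgroup of class at most two, of order at least $|G|^{1/(32\log\log|G|)}$.
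The symmetric groups show that this is essentially best possible.
For solvable groups he conjectured that the exponent can be taken to be constant \cite[Conjecture~6]{Sab22}.
This follows from Theorem~\ref{thMain}, and our method even gives a characteristic subgroup.

\begin{theorem}\label{thSolv}
There is a constant $c>0$ such that every finite solvable group $G$ has
\begin{enumerate}
\item an ab-maximal subgroup $H$ with $|H:H'|\ge|G|^c$;
\item a characteristic nilpotent subgroup of class at most $2$ and order at least $|G|^c$.
\end{enumerate}
\end{theorem}

The \emph{rank} of $G$ is the least $r$ such that every subgroup of $G$ can be generated by $r$ elements.
By Theorem~\ref{thMain}, a $p$-group of rank $r$ and exponent $p^e$ has order $p^{O(re)}$.
More is true.
A $p$-group $N$ is \emph{powerful} if $N'\leqslant N^p$ for $p$ odd, or $N'\leqslant N^4$ for $p=2$.
A basic theorem of Lubotzky and Mann \cite[Theorems~1.14 and~4.1.14]{LM87} states that a $p$-group of rank $r$ has a powerful characteristic subgroup of index at most $p^{r\lceil\log_2 r\rceil}$, with an extra factor $2^r$ if $p=2$.
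We obtain the correct order of magnitude of the exponent.

\begin{theorem}\label{thPow}
There is a constant $C$ such that every finite $p$-group of rank $r$ has a powerful characteristic subgroup of index at most $p^{Cr}$.
\end{theorem}

The proof of Theorem~\ref{thMain} runs as follows.
Let $p^a$ be the largest order of an abelian section of a minimal counterexample $G$.
Then $a$ hardly drops on passing to a section of order $|G|/p^{O(a)}$, and our aim is to contradict this.
A convexity argument turns a large abelian section into a large \emph{characteristic} subgroup of derived length at most $3$.
By iterating, we find a normal subgroup $I$ of bounded derived length and order between $p^{4a}$ and $p^{7a}$.
We carry a faithful module through the induction, and minimality forces $I$ to act almost faithfully on a module of order $p^m$, with $m$ much smaller than $a$.
Most of $I$ is then made up of boundedly many sections that embed in endomorphism rings of such small modules.
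Finally, character theory provides a subgroup $S$ of index $p^{O(a)}$ that misses a substantial part of one of these sections.
At a cost of only $p^{3m}$, a fifth of this part can be adjoined to a nearly optimal abelian section of $S$, and the result has order greater than $p^a$.

Apart from textbook facts, this proof relies only on a theorem of Thompson and a theorem of Isaacs and Passman, stated below as Theorems~\ref{thTho} and~\ref{thIP}.

\section{Large characteristic subgroups}

\subsection{Subgroups of class two}

Until Section~\ref{secApp}, all groups are finite $p$-groups for a fixed prime $p$, which may be $2$.
We write
\[
\ell(G)=\log_p|G|,\qquad \ell(G:H)=\log_p|G:H|,\qquad a(G)=\max_{H\leqslant G}\ell(H:H').
\]
If $T$ is a section of $G$ then $a(T)\le a(G)$, and if $T$ has derived length at most $d$ then $\ell(T)\le d\,a(G)$.

A \emph{$G$-module} is a finite abelian $p$-group $U$, not necessarily elementary, on which $G$ acts on the right.
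A subgroup $J\leqslant G$ \emph{stabilizes} a series $U=U_0\geqslant\dots\geqslant U_k=0$ if $[U_i,J]\leqslant U_{i+1}$ for all $i<k$.
We call $k$ the \emph{length} of the series, and we allow repeated terms.

\begin{theorem}[Thompson \cite{Tho69}]\label{thTho}
An ab-maximal $p$-group has class at most $2$.
\end{theorem}

\begin{lemma}\label{lemTho}
Every $p$-group $G$ has a subgroup $H$ of class at most $2$ with $\ell(H:H')=a(G)$.
For this subgroup, $\ell(G:H)\le\ell(G')$.
\end{lemma}
\begin{proof}
A subgroup that is minimal subject to $\ell(H:H')=a(G)$ is ab-maximal, and it satisfies $\ell(H)\ge a(G)\ge\ell(G:G')$.
\end{proof}

\subsection{Optimal filtrations}

We need to pass from arbitrary subgroups to characteristic ones.
The method below is inspired by the measuring argument of Chermak and Delgado~\cite{CD89} and by Kempf's use of convexity to single out an optimal destabilizing flag~\cite{Kem78}.

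\begin{definition}
A \emph{filtration} of a $p$-group $P$ is a function $v\colon P\to[0,2]\cup\{\infty\}$ such that $v(x)=\infty$ if and only if $x=1$, and
\[
v(xy^{-1})\ge\min\{v(x),v(y)\},\qquad v([x,y])\ge v(x)+v(y)\qquad(x,y\in P).
\]
The sets $P_t=\{x: v(x)\ge t\}$ are then normal subgroups of $P$, and we put
\[
W(v)=\int_0^1\ell(P_t)\,dt,\qquad E(v)=\int_0^2(4-2t)\,\ell(P_t)\,dt.
\]
A filtration is \emph{optimal} if it maximizes $W$ and, subject to this, maximizes $E$.
\end{definition}

\begin{lemma}\label{lemUnique}
Every $p$-group $P$ has a unique optimal filtration.
In particular this filtration is invariant under $\Aut(P)$.
\end{lemma}
\begin{proof}
The filtrations form a closed subset of $[0,2]^{P\setminus\{1\}}$ containing the zero function, and $W$ and $E$ are continuous on it.
Hence an optimal filtration exists.

Suppose $v$ and $v'$ are both optimal.
Let $0=t_1<\dots<t_k\le2$ include all their finite values.
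Let $A_i=\{x:v(x)\ge t_i\}$ and $B_j=\{x:v'(x)\ge t_j\}$, with $A_{k+1}=B_{k+1}=1$, and let $X_{ij}=A_i\cap B_j$.
For $1\le i,j\le k$ define
\begin{align*}
\mu_{ij}&=\ell(X_{ij}:X_{i+1,j}X_{i,j+1})\\
&=\ell(X_{ij})-\ell(X_{i+1,j})-\ell(X_{i,j+1})+\ell(X_{i+1,j+1}).
\end{align*}
Then $\mu_{ij}\ge0$ and
\begin{equation}\label{eqMu}
\ell(X_{ij})=\sum_{i'\ge i,\ j'\ge j}\mu_{i'j'}.
\end{equation}
Put $f(t)=\min\{t,1\}$ and $g(t)=4t-t^2$.
Since $A_i=X_{i1}$, we get
\[
W(v)=\sum_{i,j}\mu_{ij}f(t_i),\qquad E(v)=\sum_{i,j}\mu_{ij}g(t_i),
\]
and the same formulas hold for $v'$ with $t_j$ in place of $t_i$.

We now construct a midpoint of $v$ and $v'$.
For $t\ge0$ let $M_t$ be the product of the normal subgroups $X_{ij}$ with $t_i+t_j\ge2t$.
Then $M_0=P$, and $M_t=1$ for $t>2$.
The commutator $[X_{ij},X_{i'j'}]$ is contained in
\[
\{x: v(x)\ge t_i+t_{i'},\ v'(x)\ge t_j+t_{j'}\},
\]
which is either trivial or equal to some $X_{i''j''}$ with $t_{i''}\ge t_i+t_{i'}$ and $t_{j''}\ge t_j+t_{j'}$.
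Hence $[M_s,M_t]\leqslant M_{s+t}$, and the $M_t$ are the subgroups attached to a filtration $u$.

Fix $t$ and $i$.
If $j$ is least such that $t_i+t_j\ge2t$ (assuming there is such a $j$), then by \eqref{eqMu}
\[
\ell(M_t\cap A_i:M_t\cap A_{i+1})\ge\ell(X_{ij}:X_{i+1,j})=\sum_{j'\ge j}\mu_{ij'}.
\]
Summing over $i$ gives $\ell(M_t)\ge\sum_{t_i+t_j\ge2t}\mu_{ij}$.
We integrate this against the nonnegative weights defining $W$ and $E$.
Since $f$ is concave, we obtain
\begin{align*}
W(u)&\ge\sum_{i,j}\mu_{ij}\,f\Bigl(\frac{t_i+t_j}2\Bigr)\ge\frac{W(v)+W(v')}2,\\
E(u)&\ge\sum_{i,j}\mu_{ij}\,g\Bigl(\frac{t_i+t_j}2\Bigr)=\frac{E(v)+E(v')}2+\frac14\sum_{i,j}\mu_{ij}(t_i-t_j)^2.
\end{align*}
By optimality, $\mu_{ij}=0$ whenever $i\ne j$.
Now \eqref{eqMu} gives $\ell(A_i)=\ell(A_i\cap B_i)=\ell(B_i)$ for every $i$, so $v=v'$.
\end{proof}

\begin{proposition}\label{propFilt}
Let $v$ be the optimal filtration of a $p$-group $P$.
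If $H\leqslant P$ has class at most $2$, then $W(v)\ge\ell(H)$.
\end{proposition}
\begin{proof}
Write $w(R)$ for the maximum of $W$ over the filtrations of a $p$-group $R$.
Suppose $Q\nor R$, and extend the optimal filtration $u$ of $Q$ by setting $u=0$ on $R\setminus Q$.
By Lemma~\ref{lemUnique}, $u$ is invariant under conjugation by $R$.
So for $x\in Q$ and $y\in R$ we have
\[
u([y,x])=u([x,y])=u(x^{-1}x^y)\ge u(x).
\]
It follows that the extension is a filtration of $R$.
It has the same value of $W$, so $w(R)\ge w(Q)$.

Every subgroup of a $p$-group is subnormal, and therefore $w(P)\ge w(H)$.
Finally, the function equal to $1$ on $H\setminus H'$ and to $2$ on $H'\setminus\{1\}$ is a filtration of $H$, which shows that $w(H)\ge\ell(H)$.
\end{proof}

\subsection{Consequences}

We use Proposition~\ref{propFilt} only through the next three lemmas.

\begin{lemma}\label{lemLayer}
Every $p$-group $P$ has a characteristic subgroup $Q$ of derived length at most $3$ with $\ell(Q)\ge a(P)/2$.
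\end{lemma}
\begin{proof}
Let $a=a(P)$ and let $v$ be the optimal filtration.
By Lemma~\ref{lemTho} and Proposition~\ref{propFilt}, $W(v)\ge a$.
The characteristic subgroups $Q_j=\{x:v(x)>2^{-j-2}\}$ satisfy $Q_j'\leqslant Q_{j-1}$ and $Q_{-3}=1$.
Hence $Q=Q_0$ has derived length at most $3$, and $\ell(Q_j)\le\ell(Q)+ja$ for $j\ge0$.
Since $P_t\leqslant Q_j$ for $t>2^{-j-2}$,
\[
a\le\int_0^1\ell(P_t)\,dt\le\ell(Q)+a\sum_{j\ge1}j\,2^{-j-2}=\ell(Q)+a/2.\qedhere
\]
\end{proof}

Khukhro and Makarenko~\cite{KM07} proved that, in any group, a subgroup of finite index and given class can be replaced by a characteristic one of bounded index.
We need the logarithm of the index to grow only linearly.

\begin{lemma}\label{lemChar}
Let $H$ be a subgroup of class at most $2$ of a $p$-group $P$, and let $k\ge2$ be an integer.
Then $P$ has a characteristic subgroup $Q$ of class at most $k$ with
\[
\ell(P:Q)\le\frac{k+1}{k-1}\,\ell(P:H).
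\]
\end{lemma}
\begin{proof}
Let $v$ be the optimal filtration, let $s=2/(k+1)$, and let $Q=\{x:v(x)>s\}$.
Then $Q$ is characteristic.
A commutator of $k+1$ elements of $Q$ has value greater than $2$, so it is trivial.
By Proposition~\ref{propFilt},
\[
\ell(P:H)\ge\int_0^1\ell(P:P_t)\,dt\ge(1-s)\,\ell(P:Q).\qedhere
\]
\end{proof}

The third lemma may be compared with the theorem of Halasi, Podoski, Pyber and Szab\'o~\cite{HPPS24} that a commutative algebra of $n\times n$ matrices has a subalgebra with zero product and codimension at most $n$.

\begin{lemma}\label{lemSeries}
Let $U$ be a $G$-module, let $D\nor G$, and let $H\leqslant D$ have class at most $2$.
For each integer $k\ge2$ there is a $G$-invariant series of $U$ of length $k+1$ that is stabilized by a subgroup $J\leqslant D$ with
\[
\ell(D:J)\le\frac{k+1}{k-1}\bigl(\ell(D:H)+\ell(U)\bigr).
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lemChar} to $H\leqslant P=U\rtimes D$, and let $J$ be the image of $Q$ in $D$.
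Then $\ell(D:J)\le\ell(P:Q)$.
Since $G$ acts on $P$ by automorphisms and $Q$ is characteristic, $J\nor G$.
Put $U_0=U$ and $U_{i+1}=[U_i,J]=[U_i,Q]$.
These are $G$-submodules.
As $Q\nor P$ we have $U_1\leqslant Q$, and hence $U_{k+1}\leqslant\gamma_{k+1}(Q)$ is trivial.
\end{proof}

\section{Reduction to small modules}

For the induction we strengthen Theorem~\ref{thMain} to a statement about groups with a faithful module.
Fix
\[
\beta=10^7,\qquad\alpha=10^{12}-\beta-1.
\]

\begin{proposition}\label{propMain}
If $V$ is a faithful module for a $p$-group $G$, then
\[
\ell(G)\le\alpha\,a(G)+\beta\,\ell(V).
\]
\end{proposition}

This implies Theorem~\ref{thMain}.
Indeed, let $T$ be a $p$-group and let $B$ be a maximal abelian normal subgroup of $T$.
Then $C_T(B)=B$, so $B$ is a faithful $T/B$-module, and the proposition for $T/B$ gives
\begin{equation}\label{eqReduce}
\ell(T)\le\alpha\,a(T/B)+(\beta+1)\,\ell(B)\le10^{12}\,a(T).
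\end{equation}

Proposition~\ref{propMain} will be proved in Section~\ref{secProof}.
In this section we give two complementary ways of shrinking a module.
The first applies when $[V,g]=V(g-1)$ is large for some $g$, and it exploits the repetition in the Jordan structure of $g$.
(The subgroup $B(V)$ in the proof is a term of the usual weight filtration of a nilpotent operator.)

\begin{lemma}\label{lemHigh}
Let $V$ be a faithful $G$-module and let $g\in G$.
There is a $C_G(g)$-module $\widetilde V$ such that
\[
\ell(\widetilde V)\le\ell(V)-\tfrac14\,\ell([V,g])
\]
and the kernel of the action of $C_G(g)$ on $\widetilde V$ stabilizes a series of $V$ of length $3$.
\end{lemma}
\begin{proof}
The endomorphism $x=g-1$ of $V$ is nilpotent.
For an $x$-invariant subgroup $M\leqslant V$ let $K_j=\{w\in M:wx^j=0\}$, and define
\[
B(M)=\sum_{j\ge1}(K_j\cap Mx^j).
\]
We claim that
\begin{equation}\label{eqHalf}
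\tfrac12\,\ell(Mx)\le\ell(B(M))\le\tfrac12\,\ell(M).
\end{equation}
Let $n_j=\ell(K_j:K_{j-1})$.
Then $n_1\ge n_2\ge\cdots$, because $x$ embeds $K_{j+1}/K_j$ in $K_j/K_{j-1}$.
Let $B_j$ be the sum of the first $j$ terms in the definition of $B(M)$.
Since $K_{j-1}\cap Mx^j\leqslant B_{j-1}\leqslant K_{j-1}$, we have
\[
B_j/B_{j-1}\cong(K_j\cap Mx^j)/(K_{j-1}\cap Mx^j).
\]
Moreover $K_i\cap Mx^j=K_{i+j}x^j\cong K_{i+j}/K_j$, so $\ell(B_j:B_{j-1})=n_{2j}$.
Thus $\ell(B(M))=n_2+n_4+\cdots$.
Since $\ell(M)=n_1+n_2+\cdots$ and $\ell(Mx)=n_2+n_3+\cdots$, this proves \eqref{eqHalf}.

Let $V_1=B(V)$, $V_2=B(V_1)$ and $\widetilde V=V/V_1\oplus V_2$.
These are $C_G(g)$-modules, and by \eqref{eqHalf}
\[
\ell(V)-\ell(\widetilde V)=\ell(V_1:V_2)\ge\tfrac12\,\ell(V_1)\ge\tfrac14\,\ell(Vx).
\]
Suppose $h\in C_G(g)$ acts trivially on $\widetilde V$.
Then $h-1$ is a homomorphism $V\to V_1$ commuting with $x$, so it maps $B(V)$ into $B(V_1)$.
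Hence $h$ also acts trivially on $V_1/V_2$, and the kernel stabilizes the series $V\geqslant V_1\geqslant V_2\geqslant0$.
\end{proof}

The second applies when $[V,g]$ is small for all $g$ in a normal subgroup.
As in the work of Kazhdan and Polishchuk~\cite{KP21} on almost invariant operators, we pass to graphs and look for an invariant subgroup nearby.
See also \cite{PR26} for general results of this kind.

\begin{lemma}\label{lemLow}
Let $V$ be a $G$-module, let $I\nor G$, and suppose $\ell([V,g])\le\rho$ for all $g\in I$.
Then there are $G$-submodules $V_2\leqslant V_1\leqslant V$ such that
\[
[V_1,I]\leqslant V_2\qquad\text{and}\qquad\ell(V:V_1)+\ell(V_2)\le2\rho.
\]
\end{lemma}
\begin{proof}
For subgroups $X,Y\leqslant V\oplus V$ let $\delta(X,Y)=\ell(X)+\ell(Y)-2\ell(X\cap Y)$.
For $g\in I$ let $\Gamma_g=\{(wg,w):w\in V\}$.
Since $\Gamma_1\cap\Gamma_g\cong C_V(g)$, we have $\delta(\Gamma_1,\Gamma_g)\le2\rho$.
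Define
\[
F(X)=\frac1{|I|}\sum_{g\in I}\delta(X,\Gamma_g).
\]
From $(X+Y)\cap\Gamma_g\geqslant(X\cap\Gamma_g)+(Y\cap\Gamma_g)$ we get
\[
F(X+Y)+F(X\cap Y)\le F(X)+F(Y).
\]
Hence the subgroups minimizing $F$ are closed under intersection.
Let $X$ be the smallest one.

The graphs $\Gamma_g$ are permuted by the diagonal action of $G$, and they are permuted transitively by the action of $I$ on the first coordinate.
So $X$ is invariant under both actions, and $\delta(X,\Gamma_g)$ does not depend on $g$.
Therefore
\[
\delta(X,\Gamma_1)=F(X)\le F(\Gamma_1)\le2\rho.
\]
Let $V_1$ be the projection of $X$ to the first coordinate, and let $V_2=\{w:(w,0)\in X\}$.
These are $G$-submodules.
If $(w,w')\in X$ and $g\in I$ then $(wg,w')\in X$, so $[V_1,I]\leqslant V_2$.
Finally, $\ell(V_1)\ge\ell(X\cap\Gamma_1)$, while $\ell(V_2)\le\ell(X:X\cap\Gamma_1)$ because $V_2\oplus0$ meets $\Gamma_1$ trivially.
Thus $\ell(V:V_1)+\ell(V_2)\le\delta(X,\Gamma_1)$.
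\end{proof}

\section{Linear sections}

We now explain how a small module can be used to enlarge an abelian section.
If $U$ is a $G$-module, we regard the additive group $\End(U)$ as a $G$-module under conjugation.

\begin{definition}
Let $Y\leqslant X$ be normal subgroups of $G$, and let $m\ge0$ be real.
The section $X/Y$ is \emph{$m$-linear} if there are a $G/X$-module $U$ with $\ell(U)\le m$ and a $G$-equivariant embedding of $X/Y$ in the additive group $\End(U)$.
\end{definition}

\subsection{Finding linear sections}

The source of linear sections is the familiar structure of stability groups.

\begin{lemma}\label{lemStab}
Let $U=U_0\geqslant\dots\geqslant U_k=0$ be a series of $G$-modules, let $U^*=\bigoplus_iU_i/U_{i+1}$, and let $I\nor G$.
There are normal subgroups
\[
C_I(U^*)=X_1\geqslant\dots\geqslant X_k=C_I(U)
\]
of $G$ such that each $X_j/X_{j+1}$ embeds $G$-equivariantly in $\End(U^*)$, and so is $\ell(U)$-linear.
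\end{lemma}
\begin{proof}
Put $U_i=0$ for $i>k$, and let $X_j$ consist of the $x\in I$ with $[U_i,x]\leqslant U_{i+j}$ for all $i$.
For $x\in X_j$, the map $x-1$ induces an endomorphism of $U^*$ of degree $j$.
Since $xy-1=(x-1)+(y-1)+(x-1)(y-1)$ and $2j\ge j+1$, this defines a homomorphism $X_j\to\End(U^*)$.
It is $G$-equivariant and has kernel $X_{j+1}$.
\end{proof}

In particular, a group that acts faithfully on a module and stabilizes a series of length $3$ is metabelian.

\begin{lemma}\label{lemLinearize}
Let $U$ be a $G$-module with $\ell(U)\le m$, and let $I\nor G$ have derived length at most $d$.
Put $s=d(d+3)/2$.
There are normal subgroups
\[
C_I(U)=L_0\leqslant L_1\leqslant\dots\leqslant L_s\leqslant I
\]
of $G$ such that each $L_i/L_{i-1}$ is $m$-linear and $\ell(I:L_s)\le d(d+2)m$.
\end{lemma}
\begin{proof}
Write the derived series of $I$ as $1=D_0\leqslant\dots\leqslant D_d=I$, so that $D_j'=D_{j-1}$.
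We construct $G$-modules $U=M_0,M_1,\dots,M_d$, all of order $|U|$, with the following properties:
\begin{enumerate}
\item for $j\ge1$, $M_j$ is the direct sum of the factors of a $G$-invariant series of $M_{j-1}$ of length $j+2$;
\item $\ell(D_j:C_{D_j}(M_j))\le j(j+2)m$.
\end{enumerate}
Property (2) is trivial for $j=0$.
Given $M_{j-1}$, let $\overline D\nor\overline G$ be the images of $D_j$ and $G$ in $\Aut(M_{j-1})$.
The derived subgroup of $\overline D$ is the image of $D_{j-1}$.
So by (2) and Lemma~\ref{lemTho} there is $H\leqslant\overline D$ of class at most $2$ with $\ell(\overline D:H)\le(j^2-1)m$.
Lemma~\ref{lemSeries} with $k=j+1$ gives a $G$-invariant series of $M_{j-1}$ of length $j+2$, stabilized by a subgroup $J\leqslant\overline D$ with
\[
\ell(\overline D:J)\le\frac{j+2}{j}\cdot j^2m=j(j+2)m.
\]
This defines $M_j$ and proves (2).

By (1) and Lemma~\ref{lemStab}, there is a series from $C_I(M_{j-1})$ to $C_I(M_j)$ with $j+1$ factors, all $m$-linear.
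Concatenating these gives a series from $C_I(U)$ to $C_I(M_d)$ with $\sum_{j=1}^d(j+1)=s$ factors.
The bound on $\ell(I:L_s)$ is (2) for $j=d$.
\end{proof}

\subsection{Enlarging an abelian section}

The following inequality is the heart of the argument.
The gain is proportional to the size of a part of $X/Y$, which may be quadratic in $m$, whereas the loss is only linear in $m$.

\begin{proposition}\label{propGain}
Let $X/Y$ be an $m$-linear section of $G$, and let $S\leqslant G$.
Then
\[
a(G)\ \ge\ a(SX/X)+\tfrac15\,\ell\bigl(X:(S\cap X)Y\bigr)-3m.
\]
\end{proposition}
\begin{proof}
Let $Z=(S\cap X)Y$.
Since $X/Y$ is abelian, $Z\nor SX$.
Also $SZ\cap X=Z$, so
\[
SX/Z=A\rtimes T,\qquad\text{where}\quad A=X/Z,\quad T=SZ/Z\cong SX/X.
\]
Let $U$ be a $G/X$-module as in the definition of $m$-linearity.
Then $U$ is a $T$-module, and the $T$-module $A$ is a quotient of a submodule of $\End(U)$.

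By Lemma~\ref{lemTho} there is $H\leqslant T$ of class at most $2$ with $\ell(H:H')=a(T)$.
Apply Lemma~\ref{lemSeries} with $k=2$ and with $H$ in the roles of both $G$ and $D$.
We get a subgroup $J\leqslant H$ with $\ell(H:J)\le3m$ that stabilizes a series $U=U_0\geqslant U_1\geqslant U_2\geqslant U_3=0$.
Since $J'\leqslant H'$,
\[
\ell(J:J')\ge a(T)-3m.
\]
Put $U_i=U$ for $i<0$ and $U_i=0$ for $i>3$, and let
\[
E_j=\{\varphi\in\End(U):U_i\varphi\leqslant U_{i+j}\text{ for all }i\}.
\]
Then $E_{-2}=\End(U)$, $E_3=0$ and $E_iE_j\subseteq E_{i+j}$.
Every $h\in J$ acts on $U$ as an element of $1+E_1$, so $h^{-1}\varphi h-\varphi\in E_{j+1}$ for $\varphi\in E_j$.
Thus $J$ stabilizes a series of length $5$ in $\End(U)$, and hence also in $A$.
Some factor $A_1/A_2$ of the latter series has $\ell(A_1:A_2)\ge\ell(A)/5$.
Now $A_1\rtimes J$ is a section of $G$, and it maps onto the abelian group $A_1/A_2\times J/J'$.
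\end{proof}

To apply this we need a subgroup $S$ of small index that misses a good part of a given normal subgroup.
We obtain it from a character of large degree.

\begin{theorem}[Isaacs--Passman \cite{IP65}]\label{thIP}
If the largest degree of an irreducible complex character of a $p$-group is $p^e$, then the group has an abelian subgroup of index at most $p^{4e}$.
\end{theorem}

\begin{lemma}\label{lemSplit}
If $I\nor G$, then there is a subgroup $S\leqslant G$ such that
\[
\ell(G:S)\le\ell(I)\qquad\text{and}\qquad\ell(I:S\cap I)\ge\tfrac14\bigl(\ell(I)-a(I)\bigr).
\]
\end{lemma}
\begin{proof}
Choose normal subgroups $1=I_0<\dots<I_n=I$ of $G$ with $|I_j:I_{j-1}|=p$.
Let $\Omega$ be the set of sequences $(\chi_0,\dots,\chi_n)$ in which $\chi_j\in\Irr(I_j)$ and $\chi_{j-1}$ is a constituent of the restriction of $\chi_j$ to $I_{j-1}$.
Then $G$ acts on $\Omega$ by conjugation.
Since the index is prime, each such restriction is either irreducible or a sum of $p$ distinct irreducible characters that are conjugate under $I_j$.
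By induction on $n$, the sequences ending in a given $\chi\in\Irr(I)$ therefore form a single $I$-orbit, of size $\chi(1)$.
In particular $|\Omega|=\sum_\chi\chi(1)\le|I|$.

Let $\chi\in\Irr(I)$ have the largest degree, say $p^e$, and let $S$ be the stabilizer in $G$ of a sequence ending in $\chi$.
Then $|G:S|\le|I|$ and $\ell(I:S\cap I)=e$.
By Theorem~\ref{thIP}, $a(I)\ge\ell(I)-4e$.
\end{proof}

\section{Proof of the main theorem}\label{secProof}

By \eqref{eqReduce}, the following argument completes the proof of Theorem~\ref{thMain}.

\begin{proof}[Proof of Proposition~\ref{propMain}]
Suppose the proposition is false.
Choose a counterexample $(G,V)$ with $|G|$ minimal and, subject to this, with $|V|$ minimal.
Write $a=a(G)$.
Then $G\ne1$, so $a\ge1$, and
\begin{equation}\label{eqCounter}
\ell(G)>\alpha a+\beta\,\ell(V).
\end{equation}
Let $m=10^{-5}a$.

\smallskip
\emph{Step 1: if $T$ is a section of $G$ with $\ell(T)\ge\ell(G)-14a$, then $a(T)\ge a-2m$.}
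By \eqref{eqCounter}, $\ell(T)>(\alpha-14)a>0$.
A maximal abelian normal subgroup $B$ of $T$ is therefore nontrivial, and $|T/B|<|G|$.
By minimality the proposition holds for $T/B$, so \eqref{eqReduce} holds for $T$.
Hence
\[
a(T)\ge10^{-12}(\alpha-14)a\ge(1-2\cdot10^{-5})a.
\]

\smallskip
\emph{Step 2: there is $I\nor G$ of derived length at most $27$ with $4a\le\ell(I)\le7a$.}
Start with $I_0=1$.
If $I_j\nor G$ and $\ell(I_j)<4a$, then $a(G/I_j)\ge a-2m$ by Step~1.
By Lemma~\ref{lemLayer} there is a normal subgroup $I_{j+1}/I_j$ of $G/I_j$ of derived length at most $3$ with $\ell(I_{j+1}:I_j)\ge0.49a$.
The bound on the derived length also gives $\ell(I_{j+1}:I_j)\le3a$.
Let $I$ be the first $I_j$ with $\ell(I_j)\ge4a$.
It is reached in at most $9$ steps, so it has the required properties.

\smallskip
\emph{Step 3: $\ell([V,g])\le m/2$ for every $g\in I$.}
We may assume that $\rho=\ell([V,g])$ is positive.
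The conjugacy class of $g$ lies in $I$, so $\ell(G:C_G(g))\le7a$.
Let $\widetilde V$ be the module given by Lemma~\ref{lemHigh}, and let $T$ be the image of $C_G(g)$ in $\Aut(\widetilde V)$.
The kernel is metabelian by Lemma~\ref{lemStab}, so $\ell(T)\ge\ell(G)-9a$.
Since $|T|\le|G|$ and $|\widetilde V|<|V|$, the proposition holds for $(T,\widetilde V)$.
Hence
\[
\ell(G)\le9a+\alpha a+\beta\bigl(\ell(V)-\rho/4\bigr).
\]
Comparing with \eqref{eqCounter}, we get $\rho<36a/\beta<m/2$.

\smallskip
\emph{Step 4: there is a $G$-module $U$ with $\ell(U)\le m$ and $\ell(I:C_I(U))\ge2a$.}
By Step~3 we can apply Lemma~\ref{lemLow} with $\rho=m/2$.
Let $U=V/V_1\oplus V_2$, so that $\ell(U)\le m$.
The group $C_I(U)$ acts faithfully on $V$ and stabilizes the series $V\geqslant V_1\geqslant V_2\geqslant0$.
It is therefore metabelian, and $\ell(C_I(U))\le2a$.

\smallskip
\emph{Step 5: the contradiction.}
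Apply Lemma~\ref{lemLinearize} to $U$ with $d=27$.
We obtain normal subgroups
\[
C_I(U)=L_0\leqslant L_1\leqslant\dots\leqslant L_{405}=L\leqslant I
\]
of $G$ such that each $L_i/L_{i-1}$ is $m$-linear and $\ell(I:L)\le783m$.
Next apply Lemma~\ref{lemSplit} to $I/L_0\nor G/L_0$.
By Steps~2 and~4, we obtain a subgroup $S$ with $L_0\leqslant S\leqslant G$ such that
\[
\ell(G:S)\le7a\qquad\text{and}\qquad\ell(I:S\cap I)\ge a/4.
\]
Since $L_0\leqslant S$,
\[
\sum_{i=1}^{405}\ell\bigl(L_i:(S\cap L_i)L_{i-1}\bigr)=\ell(L:S\cap L)\ge a/4-783m=24217m>405\cdot50m.
\]
So one of the sections $X/Y=L_i/L_{i-1}$ satisfies $\ell(X:(S\cap X)Y)\ge50m$.
Moreover
\[
\ell(SX/X)\ge\ell(S)-\ell(I)\ge\ell(G)-14a,
\]
so $a(SX/X)\ge a-2m$ by Step~1.
Now Proposition~\ref{propGain} gives
\[
a\ge(a-2m)+10m-3m>a,
\]
a contradiction.
\end{proof}

\section{Applications}\label{secApp}

\subsection{Solvable groups}

We first show that a large abelian section forces a large characteristic subgroup of class two.

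\begin{lemma}\label{lemClassTwo}
Every finite $p$-group $P$ has a characteristic subgroup $N$ of class at most $2$ with $\ell(N)\ge a(P)/26$.
\end{lemma}
\begin{proof}
Let $b$ be the maximum of $\ell(N)$ over the characteristic subgroups $N$ of class at most $2$.
If $R$ is any characteristic subgroup of $P$, then Lemmas~\ref{lemTho} and~\ref{lemChar}, applied to $R$ with $k=2$, give $\ell(R)\le b+3\ell(R')$.
Let $Q$ be as in Lemma~\ref{lemLayer}.
Taking $R=Q'',Q',Q$ in turn, we get $\ell(Q'')\le b$, $\ell(Q')\le4b$ and $a(P)/2\le\ell(Q)\le13b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thSolv}]
A standard consequence of the P\'alfy--Wolf theorem~\cite{Pal82,Wol82} is that the Fitting subgroup $F$ of a finite solvable group $G$ has order at least $|G|^{1/4}$.
Let $c_0=10^{-12}$.
The group $F$ is the direct product of its Sylow subgroups, so by Theorem~\ref{thMain} it has a subgroup $H$ with $|H:H'|\ge|F|^{c_0}$.
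A minimal such subgroup is ab-maximal, which proves (1).
For (2), apply Lemma~\ref{lemClassTwo} to each Sylow subgroup of $F$.
The product of the resulting subgroups is characteristic in $G$, has class at most $2$, and has order at least $|F|^{c_0/26}$.
\end{proof}

\begin{remark}
Lisi and Sabatini~\cite{LS24} proved that a finite group $G$ with $|H:H'|\le|G:G'|$ for all $H\leqslant G$ is nilpotent, and asked whether it must satisfy $|G:G'|\ge|G|^\delta$ for a fixed $\delta>0$.
By Theorem~\ref{thMain} the answer is yes.
\end{remark}

\begin{remark}[Progression-free sets]
Let $r_k(G)$ be the largest size of a subset of $G$ containing no progression $x,xy,\dots,xy^{k-1}$ with $y\ne1$.
Fix $k\ge3$ and $0<\theta\le1/2$, and consider bounds of the form
\[
r_k(G)\le C|G|\exp\bigl(-c(\log|G|)^\theta\bigr)
\]
with constants $c,C>0$.
Sabatini \cite[Theorems~1.1 and~1.2]{Sab26} showed that such a bound passes from abelian groups to groups of class two, and from nilpotent groups to all finite groups.
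He noted that a positive answer to Pyber's question would close the gap between the two, the reason being that $r_k(G)/|G|\le r_k(H)/|H|$ for $H\leqslant G$.
So by Theorem~\ref{thSolv}, a bound of this form for finite abelian groups implies one for all finite groups, with the same $\theta$.
\end{remark}

\subsection{Powerful subgroups}

Let $q=p$ if $p$ is odd and $q=4$ if $p=2$.

\begin{proof}[Proof of Theorem~\ref{thPow}]
Let $G$ have rank $r$.
Then every abelian section $A$ of $G$ of exponent dividing $q$ has $\ell(A)\le2r$.
Let $N$ be maximal among the powerful characteristic subgroups of $G$, let $V=N/N^q$, and let $K=C_G(V)$.
Then $V$ is abelian, $\ell(V)\le2r$ and $N\leqslant K$.

We first bound $\ell(K:N)$.
If $M\geqslant N$ is characteristic in $G$ and $M/N^q$ is abelian, then $M'\leqslant N^q\leqslant M^q$, so $M=N$.
Hence the centre of $\overline K=K/N^q$ is exactly $V$.
If $\overline K$ had class $k\ge3$, then $\gamma_{k-1}(\overline K)V$ would be abelian and noncentral, which is impossible for the same reason.
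So $\overline K$ has class at most $2$, and $[x^q,y]=[x,y]^q=1$ for all $x,y\in\overline K$.
Thus $K/N$ is abelian of exponent dividing $q$, and $\ell(K:N)\le2r$.

Next, $G/K$ acts faithfully on $V$.
By Lemma~\ref{lemTho} it has a subgroup $H$ of class at most $2$ with $\ell(H)\ge a(G/K)$.
By Lemma~\ref{lemSeries}, a subgroup $J\leqslant H$ with $\ell(H:J)\le6r$ stabilizes a series of $V$ of length $3$.
By Lemma~\ref{lemStab}, $J$ has a normal series with two abelian factors of exponent dividing $q$, so $\ell(J)\le4r$.
Hence $a(G/K)\le10r$, and Theorem~\ref{thMain} gives $\ell(G:N)\le(10^{13}+2)r$.
\end{proof}

\begin{remark}
Theorem~\ref{thPow} is sharp up to the value of $C$.
Take the direct product of $s$ copies of a nonabelian group of order $p^3$ and exponent $q$.
It has rank at most $3s$.
Its powerful subgroups are abelian, so they have index at least $p^s$.
\end{remark}

\section{Open problems}

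Our constant is presumably very far from the truth.

\begin{question}
What is the largest admissible constant in Theorem~\ref{thMain}? Is it $1/2$?
\end{question}

By the Lazard correspondence, Theorem~\ref{thMain} has an analogue for nilpotent Lie algebras over $\F_p$ of class less than $p$.
For larger class the proof of Proposition~\ref{propFilt} does not carry over, because in characteristic $p$ a subspace that is invariant under all automorphisms need not be invariant under derivations.

\begin{question}
Is there $c>0$ such that every finite-dimensional nilpotent Lie algebra $L$, over any field, has a subalgebra $H$ with $\dim H/[H,H]\ge c\dim L$?
\end{question}

\end{document}
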